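\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\core}{\mathfrak{c}}
\newcommand{\Tor}{\mathbf{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Reidemeister torsion of isomorphic Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Reidemeister torsions of closed exact Lagrangians that are isomorphic in the Fukaya category of a Weinstein manifold with vanishing first Chern class. No hypothesis is made on fundamental groups, and the ambient manifold may be simply connected. In every such Weinstein $6$-manifold, isomorphic Lagrangian lens spaces are diffeomorphic, and isomorphic Lagrangians with positive first Betti number have the same Alexander polynomial. As an application, we find simply connected Weinstein manifolds that are diffeomorphic, have equivalent wrapped Fukaya categories, and are distinguished by torsion.
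\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent, and Reidemeister torsion tells them apart. Their cotangent bundles have equivalent wrapped Fukaya categories \cite{KL}, yet Abouzaid and Kragh \cite{AK} proved that they are not symplectomorphic. Kim \cite{Kim} therefore asked whether Fukaya categories can distinguish the simple homotopy types of Lagrangians. He proved that an isomorphism between closed exact Lagrangians in a Weinstein manifold $X$ has trivial Whitehead torsion over $\Z\pi_1(X)$.

Both \cite{AK} and \cite{Kim} use coefficients that come from the ambient manifold. They see only the image of the fundamental group of a Lagrangian in $\pi_1(X)$, and they say nothing when $X$ is simply connected. This excludes Milnor fibres and many plumbings, including the plumbings of \cite{SW}, which contain Lagrangian lens spaces. In this paper we show that the ambient fundamental group is not needed.

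Throughout, $X$ is a Weinstein manifold of finite type with $c_1(X)=0$. A \emph{brane} is a closed connected exact Lagrangian with a grading and a Spin structure. Two branes are \emph{isomorphic over $R$} if they are isomorphic in the Fukaya category of $X$ with coefficients in the ring $R$.

\begin{thm}[Theorem \ref{thm:lens}]\label{intro:lens}
Let $K$ and $L$ be branes in $X$.
\begin{enumerate}
\item If $K$ and $L$ are $3$-dimensional lens spaces and are isomorphic over $\Z$, then they are diffeomorphic.
\item Let $K$ and $L$ be homotopy lens spaces of any odd dimension $\geq3$, with fundamental groups of order $m$. Suppose that $m$ has at most two prime divisors and they are isomorphic over $\Z$, or that $m$ is a power of a prime $p$ and they are isomorphic over $\F_p$. Then they are simple homotopy equivalent. If they are lens spaces, they are diffeomorphic.
\end{enumerate}
\end{thm}

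Here a homotopy lens space is a closed manifold with finite cyclic fundamental group whose universal cover is a homotopy sphere. For example, $L(7,1)$ and $L(7,2)$ are never isomorphic, in any $X$, even over $\F_7$. We deduce Theorem \ref{intro:lens} from a comparison of torsions that holds for all rational homology spheres (Theorem \ref{thm:QHS}).

Our second result concerns $3$-manifolds with infinite first homology. Write $\Delta_K\in\Z[H_1(K)/\mathrm{Tors}]$ for the Alexander polynomial.

\begin{thm}[Theorem \ref{thm:alex}]\label{intro:alex}
Let $K$ and $L$ be $3$-dimensional branes with $b_1>0$ that are isomorphic over $\Z$. Then some isomorphism $H_1(L)/\mathrm{Tors}\cong H_1(K)/\mathrm{Tors}$ carries $\Delta_L$ to $\Delta_K$, up to sign and a monomial.
\end{thm}

Thus $0$-surgeries on knots with different Alexander polynomials are never isomorphic, even when the knots are concordant. By Meng--Taubes \cite{MT}, when $b_1>1$ the theorem says that the isomorphism class of a brane determines its Seiberg--Witten invariants, summed over torsion classes.

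The third result shows that torsion still distinguishes Weinstein manifolds after the fundamental group has been killed.

\begin{thm}[Theorem \ref{thm:exotic}]\label{intro:exotic}
For $p$ prime and $q$ prime to $p$ there are simply connected Weinstein $6$-manifolds $X_{p,q}$ with $c_1=0$ and the following properties.
\begin{enumerate}
\item They are all diffeomorphic.
\item The derived wrapped Fukaya category of $X_{p,q}$ depends only on the homotopy type of $L(p,q)$.
\item $L(p,q')$ has a Lagrangian embedding in $X_{p,q}$ if and only if it is diffeomorphic to $L(p,q)$.
\end{enumerate}
In particular, $X_{7,1}$ and $X_{7,2}$ have equivalent derived wrapped Fukaya categories and are not symplectomorphic.
\end{thm}

All of these rest on the following statement. Let $\Tor(K;E)\in\det H^*(K;E)$ be the Reidemeister torsion of $K$ with coefficients in a local system $E$. It is a number when $E$ is acyclic.

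\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Let $\alpha_i:(K,\chi_i)\to(L,\chi_i')$ be isomorphisms between branes with rank one local systems over a field. There are nonzero scalars $u_i,v_i$, depending only on $\alpha_i$, such that for all $i,j$ the induced isomorphism $H^*(K;\chi_j/\chi_i)\to H^*(L;\chi_j'/\chi_i')$ carries
\[
\Tor(K;\chi_j/\chi_i)\quad\text{to}\quad u_i\,v_j\;\Tor(L;\chi_j'/\chi_i'),
\]
up to sign and holonomies of the local systems.
\end{thm}

The local systems need not extend over $X$. We do not claim that isomorphic branes are homotopy equivalent in general, and we do not know whether the condition on $m$ in Theorem \ref{intro:lens}(2) can be dropped in dimensions above three.

\subsection{Torsion with local systems in Fukaya categories}

Floer complexes have preferred bases, so an isomorphism $\alpha$ has a torsion against every test object $(N,W)$. When $\alpha$ involves local systems, nothing forces this torsion to vanish. Our replacement for the vanishing theorem of \cite{Kim} is that \emph{it depends on $W$ only through its rank} (Proposition \ref{prop:rank}). To see this, we push the source and target of $\alpha$ towards the skeleton by the Liouville flow and filter by action. Curves that preserve the filtration level have so little energy that their boundaries on $N$ cannot detect $W$. Theorem \ref{intro:main} follows by applying this once in each argument of Floer cohomology.

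Next we need isomorphisms to which the theorem applies. An isomorphism $K\cong L$ deforms to match local systems that are infinitesimally close to the trivial one (Proposition \ref{prop:deform}). A character of $p$-power order is such a local system, because $p$-power roots of unity are $p$-adically close to $1$. The two indices in Theorem \ref{intro:main} can be used for two different primes, and two primes turn out to suffice for every $3$-dimensional lens space. For the Alexander polynomial, we deform over a power series ring. The two tori of local systems are then related only by a birational map, and we straighten this map using the conjugacy of maximal tori.

Torsion of Floer complexes was studied by Sullivan \cite{Sullivan}, and our invariance lemma is the argument of \cite[\S3]{AK} with different coefficients. The use of an action filtration to localize torsion also comes from \cite{AK}. Shrinking Lagrangians towards the skeleton is the mechanism behind generation by cocores \cite{CDGG,GPS}, and related filtrations with local systems appear in \cite{HK}. Proposition \ref{prop:deform} expresses the familiar relation between local systems and deformations of a brane \cite{FOOO}; our proof is modelled on Stallings' theorem \cite{Stallings}. Torsion as a structure on moduli of local systems is developed in \cite{NS}, and the bordism classes of isomorphic Lagrangians are compared in \cite{PS}.

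\subsection{Organization of the paper}

Section \ref{sec:torsion} fixes conventions for torsion and recalls two classical computations. Section \ref{sec:fukaya} sets up Floer theory with local systems. Theorem \ref{intro:main} and the deformation statement are proved in Section \ref{sec:core}, and the applications in Section \ref{sec:app}. The appendix contains two algebraic lemmas.

\section{Reidemeister torsion}\label{sec:torsion}

\subsection{Determinant lines}

We refer to \cite{Milnor,Turaev}. A \emph{based complex} over a field $\F$ is a finite-dimensional cochain complex $C$ with a homogeneous basis. The line $\det C=\bigotimes_i(\det C^i)^{(-1)^i}$ is canonically isomorphic to $\det H^*(C)$, so the basis gives an element $\Tor(C)\in\det H^*(C)$, defined up to sign. For a quasi-isomorphism $f:C\to D$ of based complexes, define $\tau(f)\in\F^\times/\pm1$ by
\[
(\det H^*(f))\,\Tor(C)=\tau(f)\,\Tor(D).
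\]
This depends only on $H^*(f)$ and is multiplicative under composition. Up to a universal exponent $\pm1$ it is the torsion of the mapping cone, which gives the following standard facts.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item Suppose that $C$ and $D$ have finite filtrations by subcomplexes spanned by basis elements, that $f$ preserves them, and that every $\gr_jf$ is a quasi-isomorphism. Then $\tau(f)=\prod_j\tau(\gr_jf)$.
\item If $f$ is obtained from a chain homotopy equivalence of based complexes over a commutative ring $R$ by a homomorphism $R\to\F$, then $\tau(f)$ lies in the image of $R^\times$.
\end{enumerate}
\end{lemma}

Let $E$ be a local system of finite rank on a closed connected manifold $K$. Transport a basis of one fibre to each cell of a triangulation. The cellular cochain complex then defines $\Tor(K;E)\in\det H^*(K;E)$. It can also be computed from a Morse complex \cite[\S9]{Milnor}. Changing the paths of transport multiplies it by determinants of holonomies.

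\emph{We write $\doteq$ for equality modulo the group generated by $-1$ and the determinants of the holonomies of all local systems involved.} We identify rank one local systems with characters of $H_1(K)$.

\subsection{Lens spaces and $3$-manifolds}

If $K$ is an oriented rational homology sphere, the unit and the fundamental class trivialize $\det H^*(K;\C)$. The torsion with trivial coefficients becomes a number $\Tor(K)$, which is up to sign an alternating product of the orders of the torsion subgroups of $H^*(K;\Z)$. For a character $\chi:H_1(K)\to\C^\times$ we set
\[
T_K(\chi)=|\Tor(K;\chi)|\,/\,|\Tor(K)|\quad\text{if }H^*(K;\chi)=0,\qquad T_K(\chi)=0\quad\text{otherwise.}
\]

Let $\Lambda=S^{2k-1}/(\Z/m)$ be a lens space with $k\geq2$. Let $g_i\in H_1(\Lambda)$ be the deck transformation that rotates the $i$th complex coordinate by $2\pi/m$. The group $H_1(\Lambda)$, together with the generators $g_1,\dots,g_k$ up to order and inversion, determines $\Lambda$ up to isometry. Every $\chi\neq1$ is acyclic, and
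\begin{equation}\label{eq:lens}
|\Tor(\Lambda;\chi)|=\prod_{i=1}^k|\chi(g_i)-1|.
\end{equation}
We use Franz's independence lemma in the following form \cite[\S12]{Milnor}.

\begin{lemma}\label{lem:franz}
Let $g_1,\dots,g_k,g_1',\dots,g_k'$ be generators of $\Z/d$. If $\prod|\chi(g_i)-1|=\prod|\chi(g_i')-1|$ for all characters $\chi\neq1$, then $g_i'=\pm g_i$ after reordering.
\end{lemma}

Finally, let $K$ be a closed oriented $3$-manifold with $b_1>0$, and put $H=H_1(K)/\mathrm{Tors}$. Let $\chi:H\to\F^\times$ be a character that induces an injection $\Z[H]\to\F$. Then $\chi$ is acyclic if and only if $\Delta_K\neq0$, and in that case \cite[\S14]{Turaev}
\begin{equation}\label{eq:alex}
\Tor(K;\chi)^{-1}\doteq
\begin{cases}\Delta_K(\chi)&b_1\geq2,\\ \Delta_K(\chi)/(\chi(h)-1)^2&b_1=1,\ H=\langle h\rangle.\end{cases}
\end{equation}

\section{Fukaya categories}\label{sec:fukaya}

\subsection{Floer cohomology with local systems}

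Let $\dim X=2n$, let $\lambda$ be the Liouville form, and let $\phi^s$ be the Liouville flow. We fix a trivialization of the canonical bundle, and a primitive $f_K$ of $\lambda|_K$ for every brane. The skeleton $\core$ is compact. It is the union of the finitely many stable manifolds of the Liouville flow, each of dimension at most $n$.

Fix a commutative ring $R$. An \emph{object} is a pair $(K,E)$ of a brane and a local system of finite free $R$-modules. We write $K$ for $(K,R)$. Given a Floer datum $(H,J)$, the Floer complex is
\[
CF^*((K,E),(L,E'))=\bigoplus_y\Hom_R(E_{y(0)},E'_{y(1)})\otimes\mathfrak{o}_y,
\]
where $y$ runs over the Hamiltonian chords from $K$ to $L$. The operations $\mu^d$ count perturbed holomorphic polygons weighted by parallel transport along the boundary. They commute with change of coefficient ring. As in Section \ref{sec:torsion}, we obtain a basis by transporting bases of $E$ and $E'$ from base points. We use the following standard properties; see \cite[\S\S8, 12]{Seidel} and \cite[\S2]{Ab12b}.

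\begin{enumerate}
\item[(F1)] For a suitable Floer datum, $CF^*((K,E),(K,E'))$ is a Morse complex of $K$ with coefficients in $\Hom(E,E')$ \cite{Floer}. On $HF^0$, the product is composition of maps of local systems.
\item[(F2)] Continuation maps are compatible with products. An isotopy of exact Lagrangians extends to a Hamiltonian isotopy, and gives an isomorphism of objects that acts on Floer cohomology by continuation maps.
\item[(F3)] For an object $A=(K,E)$ of rank one, let $\tr_A:HF^n(A,A)=H^n(K;R)\to R$ be integration. Then $\tr_{A'}(xy)=\pm\tr_A(yx)$ for $x\in HF^i(A,A')$ and $y\in HF^{n-i}(A',A)$.
\item[(F4)] The action $\mathcal{A}(y)$ equals $f_L(y(1))-f_K(y(0))$ up to an error that tends to zero with the $C^1$-norm of $H$. The energy of a polygon is at most the action of its output, minus the actions of its inputs, plus a curvature term. This term is small when the inhomogeneous terms are small. The same estimate holds for the continuation maps and homotopies used to prove that the unit acts as the identity; see \cite{BCS}.
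\end{enumerate}

We also use monotonicity \cite[Proposition 4.7.2]{Sikorav}. Given a closed Lagrangian $N$, a compatible almost complex structure $J_0$ and a small $\rho>0$, there is $\hbar>0$ with the following property. A nonconstant $J_0$-holomorphic curve that is proper in a ball of radius $\rho$ centred on $N$, has boundary on $N$, and passes through the centre, has area at least $\hbar$.

\subsection{Invariance of torsion}

\begin{lemma}\label{lem:invariance}
Over a field, every continuation map between Floer complexes of two given objects has torsion $\doteq1$.
\end{lemma}

\begin{proof}
Join the two Floer data by a generic path, so that each Hamiltonian on the path has finitely many chords. By multiplicativity, it suffices to treat two regular data that are both very close to one datum $(H_0,J_0)$ on the path.

Choose small disjoint neighbourhoods of the chords of $H_0$ in the space of paths. By Gromov--Floer compactness, there is $\hbar>0$ such that for all data close enough to $(H_0,J_0)$, a solution of energy less than $\hbar$ stays in one of these neighbourhoods. This applies to Floer strips, to continuation maps in both directions, and to the homotopies between their composites and the identity.

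Every generator is close to a chord of $H_0$. Filter by the action of that chord. If the data are close enough, all the maps just listed preserve the filtration, and their associated graded maps count only solutions of energy less than $\hbar$. The graded continuation map is therefore a direct sum over the chords $y$ of $H_0$. For bases obtained by transport from the endpoints of $y$, the summand for $y$ is a chain homotopy equivalence over $\Z$, tensored with the identity of $\Hom(E_{y(0)},E'_{y(1)})$. Its torsion is $\pm1$ by Lemma \ref{lem:alg}(2). Now apply Lemma \ref{lem:alg}(1).
\end{proof}

For an isomorphism $\alpha\in HF^0(A,A')$ over a field and an object $B$, put
\[
\tau_B(\alpha)=\tau\bigl(\alpha\circ-:CF^*(B,A)\to CF^*(B,A')\bigr),\qquad
\tau^B(\alpha)=\tau\bigl(-\circ\alpha:CF^*(A',B)\to CF^*(A,B)\bigr).
\]
By Lemma \ref{lem:invariance} and (F2), up to $\doteq$ these are independent of the Floer data. They are also unchanged when any of the three Lagrangians is moved by an exact isotopy and $\alpha$ is carried along.

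\section{The torsion of an isomorphism}\label{sec:core}

\subsection{Independence of the local system}

In this subsection the coefficients are a field $\F$.

\begin{proposition}\label{prop:rank}
Let $\alpha:A\to A'$ be an isomorphism of objects. Let $N$ be a brane and $W$ a local system of rank $r$ on $N$. Then
\[
\tau_{(N,W)}(\alpha)\doteq\tau_N(\alpha)^r,\qquad \tau^{(N,W)}(\alpha)\doteq\tau^N(\alpha)^r.
\]
\end{proposition}

\begin{proof}
We prove the first formula. The second is proved in the same way, with the opposite sign of $f_N$. Write $A=(K,E)$ and $A'=(L,E')$.

\emph{Step 1: the test Lagrangian.} After a small Hamiltonian isotopy, $N$ is transverse to every stable manifold. Then $P=N\cap\core$ is compact and countable, and hence totally disconnected. Cover $P$ by finitely many pairwise disjoint open subsets of $N$, each contained in a ball, and let $O$ be their union. Trivialize $W$ over each of these sets by transporting a fixed basis from the base point to the corresponding ball.

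The compact set $N\setminus O$ is disjoint from $\core$. Choose $\rho>0$ and a neighbourhood $U_0$ of $\core$ that is disjoint from the $2\rho$-neighbourhood of $N\setminus O$ in $X$. Fix a compatible almost complex structure $J_0$ that is cylindrical at infinity, and let $\hbar$ be the monotonicity constant for $(N,J_0,\rho)$.

The set $-f_N(P)\subset\R$ is compact and countable. Cover it by open intervals $I_1<\dots<I_l$ of length less than $\hbar/2$, with pairwise disjoint closures. Let $\delta>0$ be a lower bound for the distances between them, and fix $\epsilon>0$ much smaller than both $\delta$ and $\hbar$.

\emph{Step 2: shrinking.} Let $X_0$ be the interior of a Liouville subdomain containing $\core$, $K$ and $L$. The sets $U=\phi^{-s}(X_0)$ decrease to $\core$ as $s\to\infty$. Take $s$ so large that
\[
U\subset U_0,\qquad -f_N(N\cap U)\subset I_1\cup\dots\cup I_l,\qquad e^{-s}|f_K|<\epsilon,\qquad e^{-s}|f_L|<\epsilon.
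\]
Replace $K$ and $L$ by $\phi^{-s}(K)$ and $\phi^{-s}(L)$. This is an exact isotopy, so the torsions do not change. Now $K$ and $L$ lie in $U$, and their primitives are bounded by $\epsilon$.

We will only use curves with a boundary arc on $K$ or $L$. Such curves enter $U$, so we can achieve transversality with almost complex structures equal to $J_0$ outside $U$ and with inhomogeneous terms supported in $U$. Take the latter so small that the errors in (F4) are less than $\epsilon$.

All chords now lie in $U$. A chord with both ends on $K\cup L$ has action of absolute value at most $3\epsilon$. A chord $y$ from $N$ to $K$ or $L$ has action within $2\epsilon$ of $-f_N(y(0))$, which lies in a unique interval $I_j$. We call $j$ the \emph{level} of $y$.

\emph{Step 3: the filtration.} Consider a curve with one boundary arc on $N$ and the others on $K\cup L$. It has one input $y$ and one output $y'$ that start on $N$, and we allow at most two further inputs. By (F4), its energy satisfies
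\[
0\leq \mathrm{Energy}\leq f_N(y(0))-f_N(y'(0))+C\epsilon
\]
for a universal constant $C$. As $C\epsilon<\delta$, the level of $y'$ is at least that of $y$. If the levels are equal, the energy is less than $\hbar/2+C\epsilon<\hbar$.

In the latter case the boundary arc on $N$ stays in $O$. Otherwise it passes through a point of $N\setminus O$. The ball of radius $\rho$ about this point misses $U$, so the part of the curve in the ball is a proper $J_0$-holomorphic curve with boundary on $N$. This contradicts monotonicity.

\emph{Step 4: the graded pieces.} Choose cocycles $a$, $b$, $e$ representing $\alpha$, $\alpha^{-1}$ and the unit of $A$, and a cochain $h$ with $\mu^2(b,a)-e=\mu^1(h)$. These are combinations of chords of action at most $3\epsilon$ in absolute value. By Step 3, the level filtration is preserved by the differentials, by $\mu^2(a,-)$ and $\mu^2(b,-)$, and by the homotopies $\mu^3(b,a,-)$ and $\mu^2(h,-)$. By (F4) it is also preserved by the homotopy from $\mu^2(e,-)$ to the identity. The same holds with $a$ and $b$ interchanged. Hence each $\gr_j\mu^2(a,-)$ is a chain homotopy equivalence, both for $N$ and for $(N,W)$.

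The graded differentials and the maps $\gr_j\mu^2(a,-)$ count only curves whose boundary on $N$ lies in $O$, where $W$ has been trivialized. So, as a map of based complexes, $\gr_j\mu^2(a,-)$ for $(N,W)$ is the direct sum of $r$ copies of the same map for $N$. The formula follows from Lemma \ref{lem:alg}(1).
\end{proof}

\begin{thm}\label{thm:main}
Let $\alpha_i:(K,E_i)\to(L,E_i')$ be a family of isomorphisms over a field. Put
\[
u_i=\tau^L(\alpha_i)^{-1},\qquad v_i=\tau_K(\alpha_i),
\]
where the test objects carry the trivial local system. Then the isomorphism
\[
\Psi_{ij}:H^*(K;\Hom(E_i,E_j))\to H^*(L;\Hom(E_i',E_j')),\qquad x\mapsto\alpha_j\,x\,\alpha_i^{-1},
\]
satisfies
\[
(\det\Psi_{ij})\,\Tor(K;\Hom(E_i,E_j))\doteq u_i^{\rk E_j'}\,v_j^{\rk E_i}\;\Tor(L;\Hom(E_i',E_j')).
\]
\end{thm}

\begin{proof}
Write $A_i=(K,E_i)$ and $A_i'=(L,E_i')$, and consider
\[
CF^*(A_i,A_j)\xrightarrow{\ \alpha_j\circ-\ }CF^*(A_i,A_j')\xleftarrow{\ -\circ\alpha_i\ }CF^*(A_i',A_j').
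\]
By Proposition \ref{prop:rank}, the left map has torsion $v_j^{\rk E_i}$ and the right map has torsion $u_i^{-\rk E_j'}$. By (F1) and Lemma \ref{lem:invariance}, the outer complexes compute the two Reidemeister torsions.
\end{proof}

\begin{remark}
The Weinstein condition was used only to make $N\cap\core$ countable. Theorem \ref{thm:main} contains the statement on Reidemeister torsion in \cite{Kim}. Indeed, suppose that $\alpha_i$ is an isomorphism over $\Z$ tensored with a rank one local system on $X$. That local system can be moved to the test object, so $u_i\doteq v_i\doteq1$ by Proposition \ref{prop:rank} and Lemma \ref{lem:alg}(2).
\end{remark}

\subsection{Deforming an isomorphism}

\begin{proposition}\label{prop:deform}
Let $R$ be a commutative ring that is complete with respect to an ideal $\m$. Suppose that $K$ and $L$ are isomorphic over $k=R/\m$. For every character $\chi:\pi_1(K)\to1+\m$ there is a unique character $\Phi(\chi):\pi_1(L)\to1+\m$ such that $(K,\chi)\cong(L,\Phi(\chi))$ over $R$. The map $\Phi$ is a bijection and is natural in $(R,\m)$.
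\end{proposition}

\begin{proof}
By (F1), two rank one local systems on the same brane give isomorphic objects only if their characters are equal. This gives uniqueness and naturality. Bijectivity will follow from existence, by symmetry. Let $\alpha$ be an isomorphism over $k$, with inverse $\beta$, and put $G=\pi_1(L)$.

Assume first that $\m$ is nilpotent. The Floer differential from $(K,\chi)$ to a local system on $L$ is given by a matrix over $R[G]$. So there is a bounded complex $P_*$ of finite free $R[G]$-modules such that
\[
CF^*((K,\chi),(L,E'))=\Hom_{R[G]}(P_*,E')
\]
for all $E'$. Composition with $\alpha$ and $\beta$, and the homotopies showing that these maps are inverse, are likewise given by matrices over $k[G]$. By (F1) they define a chain homotopy equivalence
\[
P_*\otimes_Rk\simeq C_*(\widetilde L;k),
\]
where $\widetilde L$ is the universal cover. Under this equivalence $\alpha$ is the augmentation $H_0(\widetilde L;k)\to k$.

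Since $\widetilde L$ is connected and simply connected, for any $k$-module $M$ the complex $P_*\otimes_RM$ has $H_0=M$, and has no homology in degree $1$ or in negative degrees. Apply this to $M=\m^i/\m^{i+1}$ and use induction on $i$. We find that $P_*\otimes_RR/\m^i$ has no homology in degree $1$ or in negative degrees, and that the sequences
\[
0\to\m^i/\m^{i+1}\to H_0(P_*\otimes_RR/\m^{i+1})\to H_0(P_*\otimes_RR/\m^i)\to0
\]
are exact. By the five lemma, $H_0(P_*)$ is a free $R$-module of rank one, generated by any lift of $1\in k$. The group $G$ acts on it by a character $\chi':G\to1+\m$. As $P_*$ has no homology in negative degrees,
\[
HF^0((K,\chi),(L,\chi'))=\Hom_{R[G]}(H_0(P_*),\chi')\cong R,
\]
and a generator reduces to $\alpha$ modulo $\m$.

For general $R$, apply this to each $R/\m^i$. The characters are compatible, and the maps between the groups $HF^0$ are surjective. The Floer complex over $R$ is the inverse limit of those over $R/\m^i$, along surjective maps. So we again obtain a character $\chi'$ and a class $\tilde\alpha\in HF^0((K,\chi),(L,\chi'))$ lifting $\alpha$.

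By symmetry, $\beta$ lifts to $\tilde\beta\in HF^0((L,\chi'),(K,\chi''))$ for some $\chi''$. By (F1), $\tilde\beta\tilde\alpha$ is a map of local systems $\chi\to\chi''$ that is congruent to $1$ modulo $\m$. It is therefore invertible, and $\chi''=\chi$. In the same way $\tilde\alpha\tilde\beta$ is invertible. Thus $\tilde\alpha$ is an isomorphism.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Rational homology spheres}

\begin{lemma}\label{lem:QHS}
Let $K$ and $L$ be branes that are rational homology spheres of dimension $n\geq2$. If $(K,\chi_i)\cong(L,\chi_i')$ over $\C$ for $i=1,2$, then $T_K(\chi_2/\chi_1)=T_L(\chi_2'/\chi_1')$.
\end{lemma}

\begin{proof}
The characters have finite order, so $\doteq$ implies equality of absolute values. Apply Theorem \ref{thm:main}. The map $\Psi_{ii}:H^*(K;\C)\to H^*(L;\C)$ preserves the unit, and by (F3) it preserves integration up to sign. Hence
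\[
|\Tor(K)|=|u_iv_i|\,|\Tor(L)|\qquad(i=1,2).
\]
Put $\chi=\chi_2/\chi_1$ and $\chi'=\chi_2'/\chi_1'$. The isomorphism $\Psi_{12}$ shows that $\chi$ is acyclic if and only if $\chi'$ is. In that case
\[
|\Tor(K;\chi)|=|u_1v_2|\,|\Tor(L;\chi')|,\qquad |\Tor(K;\chi^{-1})|=|u_2v_1|\,|\Tor(L;\chi'^{-1})|.
\]
Inverting a character of finite order conjugates its torsion. Multiplying the last two equations therefore gives $|\Tor(K;\chi)|^2=|\Tor(K)/\Tor(L)|^2\,|\Tor(L;\chi')|^2$.
\end{proof}

\begin{thm}\label{thm:QHS}
Let $K$ and $L$ be branes that are rational homology spheres of dimension $n\geq2$.
\begin{enumerate}
\item If they are isomorphic over $\F_p$, there is an isomorphism $\psi_p$ from the $p$-primary part of $H_1(L)$ to that of $H_1(K)$ such that $T_K(\chi)=T_L(\chi\circ\psi_p)$ for all $\chi$ of $p$-power order.
\item If they are isomorphic over $\Z$, there is an isomorphism $\psi:H_1(L)\to H_1(K)$ such that $T_K(\chi)=T_L(\chi\circ\psi)$ for all $\chi$ whose order has at most two prime divisors.
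\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $A$ and $A'$ be the $p$-primary parts of $H_1(K)$ and $H_1(L)$. Consider complete Noetherian local $\Z_p$-algebras $(R,\m)$ with residue field $\F_p$. The rings $\Z_p[A]$ and $\Z_p[A']$ are of this kind. For such $R$, characters $\pi_1(K)\to1+\m$ are the same as $\Z_p$-algebra maps $\Z_p[A]\to R$, and similarly for $L$. By Proposition \ref{prop:deform} and the Yoneda lemma, there is an isomorphism of $\Z_p$-algebras
\[
\theta:\Z_p[A']\to\Z_p[A]\qquad\text{with}\qquad\Phi(\chi)=\chi\circ\theta.
\]
By Lemma \ref{lem:higman}, $\theta(a)=\varepsilon(a)\psi_p(a)$ for $a\in A'$, where $\varepsilon:A'\to\{\pm1\}$ and $\psi_p:A'\to A$ are homomorphisms. Since $\theta$ is bijective, so is $\psi_p$.

Take $R=\Z_p[\zeta]$, with $\zeta$ a primitive root of unity of order $|A|$, and choose an embedding of rings $R\to\C$. Every complex character of $A$ comes from $R$. Changing coefficients gives
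\begin{equation}\label{eq:match}
(K,\chi)\cong(L,\varepsilon\cdot(\chi\circ\psi_p))\quad\text{over }\C
\end{equation}
for all such $\chi$. Apply Lemma \ref{lem:QHS} to the characters $1$ and $\chi$.

(2) Now \eqref{eq:match} holds for every prime $p$. Also $\varepsilon=1$, because $K\cong L$ over $\Z_p$. Let $\psi=\bigoplus_p\psi_p$. A character whose order has at most two prime divisors can be written as $\chi_2/\chi_1$, where $\chi_1$ and $\chi_2$ have prime power order. Apply Lemma \ref{lem:QHS} to $\chi_1$ and $\chi_2$.
\end{proof}

\subsection{Lens spaces}

\begin{thm}\label{thm:lens}
Both statements of Theorem \ref{intro:lens} hold.
\end{thm}

\begin{proof}
In (1) the fundamental groups have the same order $m$, since $H^*(K;\Z)\cong H^*(L;\Z)$. In both parts, therefore, $|\Tor(K)|=|\Tor(L)|$. We identify $H_1(K)$ with $H_1(L)$ by Theorem \ref{thm:QHS}. Then
\begin{equation}\label{eq:equal}
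|\Tor(K;\chi)|=|\Tor(L;\chi)|
\end{equation}
for every $\chi\neq1$ whose order has at most two prime divisors.

(1) Write the homology group additively as $\Z/m$, and let $\mathbf g=(g_1,g_2)$ and $\mathbf g'=(g_1',g_2')$ be the generators in \eqref{eq:lens} for $K$ and $L$. Let $S$ be the group of signed permutations of two coordinates. For each prime $p$ dividing $m$, let $m_p$ be the largest power of $p$ dividing $m$, and put
\[
S_p=\{w\in S: w\mathbf g\equiv\mathbf g'\bmod m_p\}.
\]
By \eqref{eq:equal} and Lemma \ref{lem:franz}, applied with $d=m_p$ and $d=m_pm_q$, these sets are nonempty and any two of them meet. We claim that they have a common element.

If $m_p=2$ then $S_p=S$, and we may ignore $p$. Otherwise $g_i\not\equiv-g_i\bmod m_p$. The stabilizer of $\mathbf g$ modulo $m_p$ is then one of
\[
\{1\},\qquad\{1,\sigma\},\qquad\{1,-\sigma\},
\]
where $\sigma$ exchanges the coordinates, and $S_p$ is a left coset of this stabilizer. If some $S_p$ has one element, that element lies in all the others. If not, recall that two cosets of the same subgroup that meet are equal. So there are at most two distinct sets among the remaining $S_p$, and these meet. This proves the claim.

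By the Chinese remainder theorem, $w\mathbf g=\mathbf g'$ in $\Z/m$ for some $w\in S$. Hence $K$ and $L$ are diffeomorphic.

(2) Here \eqref{eq:equal} holds for all $\chi\neq1$. For lens spaces, the conclusion follows from \eqref{eq:lens} and Lemma \ref{lem:franz}.

For homotopy lens spaces of dimension $2k-1$, we use two classical facts \cite[\S14E]{Wall}, \cite{Milnor}. Fix a generator $g$ of the fundamental group, now written multiplicatively. First, $K$ is homotopy equivalent, compatibly with $g$, to the lens space $\Lambda_r$ with generators $g,\dots,g,g^r$, for some $r$ prime to $m$. Second, the Whitehead group of a finite cyclic group is the group of units of its integral group ring modulo the units $\pm g^j$, and it vanishes for $m\leq2$. So we may assume $m\geq3$.

The Whitehead torsion of $K\simeq\Lambda_r$, or its inverse, is represented by a unit $w$ with $|\Tor(K;\chi)|=|\chi(w)|\,|\Tor(\Lambda_r;\chi)|$. Define $r'$ and $w'$ for $L$ in the same way. Choose $c>0$ with $cr'\equiv r\bmod m$, and put
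\[
z=w\,w'^{-1}\,(1+g^{r'}+\dots+g^{(c-1)r'}).
\]
By \eqref{eq:lens} and \eqref{eq:equal}, $|\chi(z)|=1$ for all $\chi\neq1$. Add to $z$ a multiple of $\Sigma=1+g+\dots+g^{m-1}$ to obtain $\sum z_jg^j$ whose augmentation $e$ satisfies $|e|\leq m/2$. Note that $e\equiv\pm c$ is prime to $m$. Parseval's identity gives
\[
m-1+e^2=m\sum z_j^2\geq m|e|,
\]
that is, $(|e|-1)(|e|-m+1)\geq0$. Thus $|e|=1$ and $\sum z_j^2=1$.

It follows that $r'\equiv\pm r$. Since $\Lambda_r$ and $\Lambda_{-r}$ are diffeomorphic compatibly with $g$, we may take $r'=r$ and $c=1$. Then $w\,w'^{-1}\equiv\pm g^j$ modulo $\Sigma$. Both sides have augmentation $\pm1$ and $m\geq3$, so they are equal. Hence the composite $K\simeq\Lambda_r\simeq L$ is simple.
\end{proof}

\begin{remark}
Characters of prime power order would not suffice for part (1). The lens spaces $L(231,53)$ and $L(231,86)$, familiar from the study of homology cobordism \cite{GL}, are not diffeomorphic. But their torsions can be matched at all characters of orders $3$, $7$ and $11$.
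\end{remark}

\subsection{The Alexander polynomial}

\begin{thm}\label{thm:alex}
The statement of Theorem \ref{intro:alex} holds.
\end{thm}

\begin{proof}
The lattices $H=H_1(K)/\mathrm{Tors}$ and $H'=H_1(L)/\mathrm{Tors}$ have the same rank $b$. Let $R\cong\Z[[t_1-1,\dots,t_b-1]]$ be the completion of $\Z[H]$ at its augmentation ideal, with completed augmentation ideal $\m$. Let $t:H\to1+\m$ be the tautological character. Define $R'$ and $t'$ for $L$ in the same way.

\emph{Step 1: a birational map.} Proposition \ref{prop:deform} gives a character $\varphi(t)=\Phi(t)$ with $(K,t)\cong(L,\varphi(t))$ over $R$. Since $1+\m$ is torsion-free, $\varphi(t)$ factors through $H'$, and it defines a continuous homomorphism $\varphi^*:R'\to R$. The same construction with $K$ and $L$ interchanged gives an inverse, by naturality of $\Phi$. So $\varphi^*$ is an isomorphism.

Let $\Omega$ be an algebraic closure of the fraction field of $R$, and let $\gamma$ be an automorphism of $\Omega$ that fixes $\Q(H)$ pointwise. Changing coefficients along $\gamma$ gives $(K,t)\cong(L,\gamma\varphi(t))$ over $\Omega$. By (F1), $\gamma\varphi(t)=\varphi(t)$. Thus $\varphi(t)$ takes values in the fixed field of all such $\gamma$, which is $\Q(H)$. The same holds for the inverse. Hence $\varphi$ is a birational map from $\Hom(H,\C^\times)$ to $\Hom(H',\C^\times)$.

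\emph{Step 2: a functional equation.} Let $R_2=\Z[[t-1,s-1]]$ be the completed tensor square of $R$. Over its fraction field we have two isomorphisms
\[
(K,t)\cong(L,\varphi(t)),\qquad (K,s)\cong(L,\varphi(s)).
\]
The characters $s/t$ and $\varphi(s)/\varphi(t)$ induce injections of $\Z[H]$ and $\Z[H']$, as one sees by setting $t=1$. One is acyclic if and only if the other is. So $\Delta_K=0$ if and only if $\Delta_L=0$, and we may assume that neither vanishes.

Apply Theorem \ref{thm:main}. By Lemma \ref{lem:alg}(2), the scalar $u_1$ is a unit of $R$ in the variables $t$, and $v_2$ is a unit of $R$ in the variables $s$. The holonomy ambiguity is also a product of such units. For $b\geq2$, formula \eqref{eq:alex} therefore gives
\begin{equation}\label{eq:functional}
\Delta_K(s/t)=u(t)\,v(s)\,\Delta_L(\varphi(s)/\varphi(t)),\qquad u,v\in R^\times.
\end{equation}
For $b=1$ there is an extra factor, the inverse square of $(\varphi(s)/\varphi(t)-1)/(s/t-1)$. This quotient is a unit of $R_2$, since $\varphi^*$ is an isomorphism. It is a function of $t$ times a function of $s$, since a birational map of $\C^\times$ is a M\"obius transformation. So \eqref{eq:functional} holds for $b=1$ as well. Setting $t=1$, and then $s=1$, shows that $v$ and $u$ are rational functions.

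\emph{Step 3: conclusion.} By Lemma \ref{lem:toric}, some isomorphism $H'\cong H$ carries $\Delta_L$ to $c\,h\,\Delta_K$, with $c\in\C^\times$ and $h\in H$. Both polynomials are integral, so $c\in\Q$.

An integer $d$ divides $\Delta_K$ in $\Z[H]$ if and only if it divides $\Delta_K(s/t)$ in $R_2$. This is because $(\Z/d)[H]$ injects into $R/d$. Since $\varphi^*$ is an isomorphism, the analogous statement holds for $\Delta_L$ and $\Delta_L(\varphi(s)/\varphi(t))$. As $u$ and $v$ are units, \eqref{eq:functional} shows that $\Delta_K$ and $\Delta_L$ are divisible by the same integers. Hence $c=\pm1$.
\end{proof}

\subsection{Simply connected Weinstein manifolds}

Let $p$ be prime. Attach a subcritical Weinstein $2$-handle to $D^*L(p,q)$ along an isotropic circle that generates the fundamental group. Choose the framing for which the trivialization of the canonical bundle extends. Let $X_{p,q}$ be the completion. It is simply connected and has $c_1=0$.

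\begin{thm}\label{thm:exotic}
The manifolds $X_{p,q}$ have the properties stated in Theorem \ref{intro:exotic}.
\end{thm}

\begin{proof}
(1) The Weinstein domain and its boundary are simply connected. The reduced homology is $\Z$ in degrees $2$ and $3$ and vanishes otherwise. By Smale \cite{Smale}, there is a handle decomposition with one handle of each index $0$, $2$, $3$. As $w_2=0$, the first two handles form $S^2\times D^4$. The $3$-handle is attached along a null-homologous, hence null-homotopic, $2$-sphere in $S^2\times S^3$. This sphere is unknotted by Haefliger \cite{Haefliger}, and its framing is unique because $\pi_2SO(3)=0$. So the domain is diffeomorphic to $(S^2\times D^4)\natural(S^3\times D^3)$.

(2) Attaching a subcritical handle does not change the derived wrapped Fukaya category \cite{GPS}. That of $T^*L(p,q)$ depends only on the homotopy type of $L(p,q)$ \cite{KL}.

(3) The zero section $K$ is a Lagrangian copy of $L(p,q)$. Let $L$ be a Lagrangian diffeomorphic to $L(p,q')$. It is Spin and has $H^1(L;\R)=0$, so it admits a brane structure. We show that $K$ and $L$ are isomorphic over $\F_p$ up to a shift, by a standard argument (compare \cite{Ab12b}).

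By \cite{GPS,Ab11,Ab12a}, the wrapped Fukaya category over $\F_p$ embeds fully faithfully in modules over $\mathcal B=C_{-*}(\Omega K;\F_p)$. This algebra lies in nonpositive degrees, and $H^0\mathcal B=\F_p[\Z/p]$ is a local ring. A brane gives a module $M$ with finite-dimensional cohomology, no self-extensions of negative degree, and one-dimensional degree zero endomorphisms.

Let $a\leq b$ be the extreme degrees in which $H^*M\neq0$. Then
\[
\operatorname{Ext}^{a-b}_{\mathcal B}(M,M)=\Hom_{H^0\mathcal B}(H^bM,H^aM).
\]
This is nonzero, because $H^bM$ has the simple module $\F_p$ as a quotient and $H^aM$ has it as a submodule. So $a=b$. The resulting endomorphism of $H^aM$ has rank one and must be a scalar, so $H^aM=\F_p$. Thus every brane is a shift of the same module.

After regrading, $K$ and $L$ are isomorphic over $\F_p$. By Theorem \ref{thm:lens} they are diffeomorphic.
\end{proof}

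\appendix

\section{Two algebraic lemmas}

The first lemma is a known $p$-adic form of Higman's theorem \cite{Higman}.

\begin{lemma}\label{lem:higman}
Let $A$ be a finite abelian $p$-group. Every unit of $p$-power order in $\Z_p[A]$ has the form $\pm a$ with $a\in A$.
\end{lemma}

\begin{proof}
Let $x=\sum x_aa$ be such a unit. For every character $\chi$ of $A$ over $\overline{\Q}_p$, the value $\chi(x)$ is a $p$-power root of unity. The formula $x_a=|A|^{-1}\sum_\chi\chi(x)\chi(a)^{-1}$ shows that $x_a\in\Z[1/p,\zeta]$ for some $p$-power root of unity $\zeta$. The minimal polynomial of $\zeta$ over $\Q$ stays irreducible over $\Q_p$, so $\Q(\zeta)\cap\Q_p=\Q$. Hence $x_a\in\Z[1/p]\cap\Z_p=\Z$. Parseval's identity now gives $\sum x_a^2=1$.
\end{proof}

\begin{lemma}\label{lem:toric}
Let $H,H'$ be lattices, and put $T=\Hom(H,\C^\times)$ and $T'=\Hom(H',\C^\times)$. Let $\Delta\in\C[H]$ and $\Delta'\in\C[H']$ be nonzero. Suppose that there are a birational map $\varphi:T\dashrightarrow T'$ and rational functions $u,v$ on $T$ with
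\[
\Delta(s/t)=u(t)\,v(s)\,\Delta'(\varphi(s)/\varphi(t)).
\]
Then there is an isomorphism of algebraic groups $\psi:T\to T'$ such that $\Delta$ and $\Delta'\circ\psi$ agree up to a scalar and a monomial.
\end{lemma}

\begin{proof}
After multiplying by monomials, we may assume that the supports of $\Delta$ and $\Delta'$ contain the identity. Let $A\subset H$ be the subgroup generated by the support of $\Delta$. Let $\bar A$ be its saturation, and put $\bar T=\Hom(\bar A,\C^\times)$. We use primes for the corresponding objects attached to $\Delta'$.

The translates $s\mapsto\Delta(s/t)$ span the space $V$ generated by the monomials of $\Delta$. They define a map $T\to\mathbb P(V)$. The closure of its image has function field $\C(A)$, and the algebraic closure of this field in $\C(H)$ is $\C(\bar A)$. Let $Y$ be the normalization of the closure of the image in $\C(\bar A)$. It is a projective toric variety for $\bar T$, with an ample line bundle $\mathcal L$ pulled back from $\mathbb P(V)$.

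By the functional equation, $f\mapsto v\cdot(f\circ\varphi)$ is a linear isomorphism $V'\to V$. It intertwines the maps to projective space via $\varphi$. So $\varphi$ induces an isomorphism $(Y,\mathcal L)\cong(Y',\mathcal L')$, which we use to identify the two pairs. The product $u(t)v(s)$ is then a rational function on $Y\times Y$. Fixing one variable at a general point shows that $u$ and $v$ are rational functions on $Y$.

Let $D\subset Y\times Y$ be the closure, with multiplicities, of the divisor of $\Delta(s/t)$ on $\bar T\times\bar T$. Its components are invariant under the diagonal action of $\bar T$, so they dominate both factors. The remaining components of the divisor of $\Delta(s/t)$ on $Y\times Y$ lie in the toric boundary and do not dominate both factors. Neither does any component of the divisor of $u(t)v(s)$. The functional equation therefore gives $D=D'$.

The automorphisms $g$ of $Y$ with $g^*\mathcal L\cong\mathcal L$ and $(g\times g)D=D$ form a linear algebraic group $G$. It contains both $\bar T$ and $\bar T'$. A torus acting faithfully on $Y$ has dimension at most $\dim Y$, so both are maximal tori of $G$. Hence some $g\in G$ conjugates $\bar T$ to $\bar T'$, by an isomorphism $\bar\psi$.

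The automorphism $g$ maps the open $\bar T$-orbit to the open $\bar T'$-orbit, and in the coordinates of the two tori it has the form $t\mapsto c\,\bar\psi(t)$. Since $g\times g$ preserves $D$, the Laurent polynomials $\Delta(s/t)$ and $\Delta'(\bar\psi(s/t))$ have the same divisor on $\bar T\times\bar T$. So $\Delta$ and $\Delta'\circ\bar\psi$ agree up to a scalar and a monomial.

Finally, $\bar A$ and $\bar A'$ are direct summands of lattices of the same rank. The isomorphism $\bar A'\to\bar A$ dual to $\bar\psi$ therefore extends to an isomorphism $H'\to H$.
\end{proof}

\end{document}
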